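\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KQ}{\mathsf{KQ}}
\newcommand{\kq}{\mathsf{kq}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\kgl}{\mathsf{kgl}}
\newcommand{\MZ}{\mathsf{M}\Z}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf{K}^{\mathrm{M}}}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\etop}{\eta_{\mathrm{top}}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
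\newcommand{\Forg}{\mathsf{Forg}}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\CH}{CH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Splitting vector bundles of corank one over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $X$ be a smooth affine scheme of relative dimension $r\geq 4$ over $\Z$, or over a ring of $S$-integers in a number field. We prove that a vector bundle of rank $r$ on $X$ has a nowhere vanishing section if and only if its Chow--Witt Euler class is zero. The rank is one less than the Krull dimension, so this is an arithmetic counterpart of Murthy's splitting conjecture. No prime is inverted. The proof compares the unstable obstruction groups in mixed characteristic with hermitian $K$-groups, and removes the secondary obstruction by means of the slice filtration.
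\end{abstract}

\tableofcontents

\section{Introduction}

Serre showed that a vector bundle on a noetherian affine scheme splits off a trivial line bundle when its rank exceeds the dimension. In rank equal to the dimension there is one obstruction. For smooth varieties over an algebraically closed field it is the top Chern class \cite{Mu}. Over a perfect field it is the Euler class of Barge and Morel in the Chow--Witt group \cite{BM,Mo}. For other results in top rank see \cite{MMR} on finitely generated rings and \cite{Sch} on rings with infinite residue fields. The splitting problem is the origin of Chow--Witt groups, and thereby of Milnor--Witt motivic cohomology.

In corank one a secondary obstruction appears. Murthy conjectured that the top Chern class still suffices over an algebraically closed field. Asok and Fasel proved this up to dimension four in characteristic $\neq2$, see \cite{AF}. Asok, Bachmann and Hopkins proved it in all dimensions in characteristic zero \cite{ABH}. The problem over the real numbers is studied in \cite{AFL}. These works rest on Morel's theory of strictly $\A^1$-invariant sheaves, which requires a base field.

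The stable invariants are now available over $\Z$. Calm\`es, Harpaz and Nardin constructed the hermitian $K$-theory spectrum $\KQ$ \cite{CHN}. Kolderup, R\"ondigs and {\O}stv{\ae}r used its slices to define Milnor--Witt motivic cohomology over Dedekind schemes \cite{KRO}, and R\"ondigs computed the zeroth stable stem over $\Z$ \cite{Ro2}. We show that such invariants solve the unstable splitting problem over $\Z$ in corank one.

\begin{theorem}\label{thm:main}
Let $R$ be the ring of $S$-integers in a number field, where $S$ is a finite, possibly empty, set of primes. Let $X$ be a smooth affine $R$-scheme of relative dimension $r\geq 4$, and let $P$ be a vector bundle of rank $r$ on $X$. Then $P\cong P'\oplus\OO_X$ for some vector bundle $P'$ if and only if the Euler class
\[
e(P)\in\widetilde{\CH}{}^{r}(X,\det P^\vee)
\]
is zero.
\end{theorem}

Note that $\dim X=r+1$. There is no hypothesis on the real points of $X$, on its fibers, or on its residue characteristics. The Chern class cannot replace the Euler class: for even $r$, the tangent bundle of $\sum_{i=0}^r x_i^2=1$ over $\Z[\frac12]$ is stably trivial but has no nowhere vanishing section. To our knowledge, Theorem~\ref{thm:main} is the first complete splitting criterion in corank one for arithmetic schemes of arbitrarily large dimension. Our argument does not cover $r=2,3$.

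There are two main difficulties. The first is that the obstruction groups at points of characteristic $p$ are defined by $\A^r\smallsetminus0$ over a discrete valuation ring. Its homotopy sheaves are not known to be strictly $\A^1$-invariant or to satisfy purity. We bound these groups by applying the functor $i^*j_*$, which passes from the generic fiber to the special fiber, to the Postnikov layers known in characteristic zero \cite{ABH,RSO}. Theorem~\ref{thm:dvr} shows that the relevant groups inject into hermitian $K$-groups, apart from classes that carry a unit of a finite field. Those classes die on curves, by the theorem of Bass, Milnor and Serre. The use of $i^*j_*$ to carry information to characteristic $p$ is familiar from Frankland--Spitzweck \cite{FS}, and the use of left Kan extensions for base change comes from \cite{EHKSY}.

The second difficulty is a group $\Z/2$, generated by $\eta\etop$, which remains at each closed point of odd characteristic. Over an algebraically closed field it disappears because $\CH_0(X)$ is divisible. This can fail for arithmetic $X$. We use instead that $\eta\etop$ is detected by $\tau\eta^2$ in the slice filtration, and that $\tau$ annihilates zero-cycles modulo $2$ on an affine surface over a finite field. Behind this lies the relation between the Arason invariant and the second Chern class found in \cite{EKLV}.

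\subsubsection*{Outline of the paper}

Section~\ref{sec:euler} recalls hermitian $K$-theory and the Euler class. Section~\ref{sec:surface} shows that classes supported at closed points die on surfaces. Sections~\ref{sec:conn} and~\ref{sec:psi} study punctured affine space over a discrete valuation ring. Section~\ref{sec:local} compares the unstable and the hermitian obstruction groups, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\subsubsection*{Notation}

The symbols $R,X,P,r$ keep their meaning from Theorem~\ref{thm:main}. We write $X_{(n)}$ for the set of points whose closure has dimension $n$; these have codimension $r+1-n$. As in \cite{KRO} we put $\Sigma^{s+(w)}=\Sigma^{s+w,w}$ and $\pi_{s+(w)}=\pi_{s+w,w}$. Thus a unit $[u]$ and the Hopf maps $\eta$, $\etop$, $\nu$ have degrees $0-(1)$, $0+(1)$, $1+(0)$, $1+(2)$. Sheaves, homotopy sheaves and truncations refer to the Nisnevich topology. We use the same symbol for a motivic spectrum and its underlying sheaf of spectra. The category of $\A^1$-invariant sheaves of spectra is $\SH^{S^1}$, and $\bS_n\in\SH^{S^1}$ is the suspension spectrum of $\Gm^{\wedge n}$.

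Over a perfect field we use the following results of Morel \cite{Mo} without comment.
\begin{itemize}
\item Motivic localization $\Lmot$ preserves connectivity. Connectivity of a pointed motivic space can be tested on function fields.
\item The homotopy sheaves of objects of $\SH^{S^1}$, and the higher homotopy sheaves of motivic spaces, are strictly $\A^1$-invariant. Such sheaves are unramified, and exactness can be tested on function fields.
\item Contraction $M\mapsto M_{-1}$ is exact and computes the homotopy sheaves of $\Omega_{\Gm}$. At a point $x$ of codimension $c$ of a smooth variety, the local cohomology of $M$ is $M_{-c}(k(x))$, placed in degree $c$.
\item For $n\geq1$ we have $\pi_0\bS_n=\KMW_n$, and maps $\KMW_n\to M$ are global sections of $M_{-n}$.
\end{itemize}

\section{Hermitian $K$-theory and the Euler class}\label{sec:euler}

\begin{theorem}[\cite{CHN}, see also {\cite[Theorem 2.1]{KRO}}]\label{thm:chn}
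There is a motivic ring spectrum $\KQ$, stable under base change, which represents homotopy symmetric Grothendieck--Witt theory on regular schemes. It has the following properties.
\begin{enumerate}
\item There is a Wood cofiber sequence of $\KQ$-modules $\Sigma^{(1)}\KQ\xrightarrow{\eta}\KQ\xrightarrow{\Forg}\KGL$.
\item If $i$ is a closed immersion of regular schemes with normal bundle $N$, the fundamental class induces an equivalence $\Th(-N)\wedge\KQ\simeq i^!\KQ$.
\end{enumerate}
\end{theorem}

For a field or a discrete valuation ring and $n\geq0$, the group $\pi_{n+(0)}\KQ$ is the classical higher Grothendieck--Witt group of nondegenerate symmetric bilinear forms \cite[Corollary 1.3.10]{C9}, \cite{HS}. For a field, $\pi_{0+(1)}\KQ$ is the Witt group, and $\pi_{1+(2)}\KQ$ is an odd Witt group, hence zero.

\begin{lemma}\label{lem:fields}
Let $F$ be a field.
\begin{enumerate}
\item The unit maps $\GW(F)\to\pi_{0+(0)}\KQ(F)$ and $\KMW_1(F)\to\pi_{0-(1)}\KQ(F)$ are isomorphisms.
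\item The group $\pi_{1+(1)}\KQ(F)$ is generated by $\eta\etop$. It has order two if $\Char F\neq2$ and is zero if $\Char F=2$.
\item The group $\pi_{1+(0)}\KQ(F)$ is generated by $\etop$ and the elements $[u]\eta\etop$. It is zero if $\Char F=2$.
\item Multiplication by $\eta^2$ is zero on $\pi_{1-(1)}\KQ(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the boundary map of the Wood sequence and $\beta$ the Bott element. The assertion on $\GW(F)$ was recalled above. In the exact sequence
\[
K_1(F)\xrightarrow{H}\pi_{0-(1)}\KQ\xrightarrow{\eta}\GW(F)\to\Z
\]
the first map sends $u$ to $[u]H(\beta)$, and the kernel of the last map is generated by the elements $\eta[u]$. So $\KMW_1(F)$ surjects onto $\pi_{0-(1)}\KQ$. It injects because it injects into $\GW(F)\times K_1(F)$.

Since $\pi_{1+(2)}\KQ=0$, the group $\pi_{1+(1)}\KQ$ is the cokernel of the rank map $\pi_{2+(2)}\KQ\to\Z$ on skew-symmetric forms, and it is generated by $H(\beta^2)$. The image of the rank map is $2\Z$ if $\Char F\neq2$. It is $\Z$ if $\Char F=2$, because $\langle1\rangle$ is then skew-symmetric.\footnote{In characteristic two this differs from \cite[Lemma 4.2]{KRO} and agrees with the $2$-periodicity recorded in \cite{Ro2}. We use the slice computations of \cite{KRO} only in odd characteristic.} Next consider
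\[
K_1(F)\xrightarrow{H}\pi_{1+(0)}\KQ\xrightarrow{\eta}\pi_{1+(1)}\KQ,
\]
where the first map is $u\mapsto[u]H(\beta^2)$. This settles characteristic two. Otherwise note that $\Forg$ kills the image of $H$, since $\Forg\,H(\beta^2)$ is a torsion element of $K_0(F)$. On the other hand $\Forg(\etop)=-1\in K_1(F)$. Hence $\eta\etop\neq0$, which proves (2) and (3). It also follows that $\Forg$ and $\eta$ have the same kernel on $\pi_{1+(0)}\KQ$. This gives (4), because $\Forg\circ\eta=0$.
\end{proof}

Let $A$ be a sheaf of spectra on the small Nisnevich site of $X$. Write $A_{\leq n}$ for the colimit, over closed subsets $Z$ of dimension at most $n$, of the spectra of sections with support in $Z$. Write $A_x$ for the spectrum of sections over $\Spec\OO^h_{X,x}$ with support in $x$. There are cofiber sequences
\begin{equation}\label{eq:niveau}
A_{\leq n-1}\to A_{\leq n}\to\bigoplus_{x\in X_{(n)}}A_x .
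\end{equation}
If $A$ is $m$-connective and $x$ has codimension $c$, then $A_x$ is $(m-c)$-connective.

Let $G$ be the sheaf of spectra on $X$ defined by $\Th(P)\wedge\KQ\in\SH(X)$. For $x$ of codimension $c$, purity gives
\begin{equation}\label{eq:Gx}
\pi_nG_x\cong\pi_{a+(b)}\KQ(k(x)),\qquad a=n+c-r,\quad b=c-r .
\end{equation}

\begin{defn}
The Chow--Witt group $\widetilde{\CH}{}^r(X,\det P^\vee)$ is the homology of
\[
\bigoplus_{x\in X_{(2)}}\pi_1G_x\to\bigoplus_{x\in X_{(1)}}\pi_0G_x\to\bigoplus_{x\in X_{(0)}}\pi_{-1}G_x .
\]
\end{defn}

By Lemma~\ref{lem:fields} the summands are twisted copies of $\KMW_1(k(x))$, $\GW(k(x))$ and $\W(k(x))$. This is the usual Rost--Schmid complex; see \cite{DFJ} for general base schemes.

By general position $P$ has a section $s$ whose zero scheme has dimension at most one. Pulling back the tautological class of $\Th(P)$ along $s$ gives $e(s)\in\pi_0G_{\leq1}$, the class of the self-dual Koszul complex. The \emph{Euler class} $e(P)$ is its image in the Chow--Witt group. Two such sections are joined by a section over $X\times\A^1$ whose zero scheme has dimension at most two. By homotopy invariance, the image of $e(s)$ in $\pi_0G_{\leq2}$ is independent of $s$, and hence so is $e(P)$. In particular $e(P)=0$ if $P$ has a nowhere vanishing section.

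\section{Closed points on affine surfaces}\label{sec:surface}

Let $\kq$ be the very effective cover of $\KQ$ over a field of odd characteristic. By \cite{ARO}, or \cite[Section 4]{KRO}, there is a cofiber sequence $\Sigma^{(1)}\kq\to\kq\to\kgl$, and
\[
\s_1\kq\simeq\Sigma^{1,1}\MZ/2,\qquad\s_2\kq\simeq\Sigma^{2,2}\MZ/2\oplus\Sigma^{4,2}\MZ .
\]
Passing to effective covers gives cofiber sequences
\begin{equation}\label{eq:woodq}
\Sigma^{(1)}\f_{q-1}\kq\xrightarrow{\eta}\f_q\kq\to\Sigma^{q+(q)}\kgl\qquad(q\geq1),
\end{equation}
whose last term is $q$-connective.

\begin{lemma}\label{lem:f3}
The spectrum $\f_3\kq$ is connective. The group $\pi_{0+(0)}\f_3\kq(F)$ is a quotient of $\I^3(F)$, and the map $\pi_{1+(1)}\f_3\kq(F)\to\pi_{1+(1)}\KQ(F)$ is zero.
\end{lemma}

\begin{proof}
By \eqref{eq:woodq} each $\f_q\kq$ is connective, and $\eta^3\colon\Sigma^{(3)}\kq\to\f_3\kq$ is surjective on $\pi_{0+(\star)}$. Recall that $\pi_{0-(\star)}\kq=\KMW_\star$. The hyperbolic element $\mathsf h$ kills $\eta\in\pi_{0+(1)}\f_1\kq=\pi_{0+(1)}\kq$. So $\pi_{0+(0)}\f_3\kq$ is a quotient of $\KMW_3/\mathsf h=\I^3$. The cases $q=3,2$ of \eqref{eq:woodq} show that every element of $\pi_{1+(1)}\f_3\kq$ maps to a multiple of $\eta^2$ in $\KQ$. Now apply Lemma~\ref{lem:fields}(4).
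\end{proof}

\begin{proposition}\label{prop:surface}
The map $\pi_0G_{\leq0}\to\pi_0G_{\leq2}$ is zero.
\end{proposition}

\begin{proof}
Let $x$ be a closed point, lying in the fiber $X_k$ over a residue field $k$ of $R$. By \eqref{eq:Gx} and Lemma~\ref{lem:fields} we may assume that $\Char k$ is odd. Then $\pi_0G_x$ is generated by $\eta\etop$. Poonen's Bertini theorem with prescribed Taylor coefficients \cite{Po} yields a smooth closed surface $T\subset X_k$ through $x$. Let $N$ be its normal bundle in $X$, so that $\xi=P|_T-N$ has virtual rank one. For $\mathsf E\in\SH(k)$ put
\[
\mathsf E^\xi(T)=[\mathbf 1_T,\Th(\xi)\wedge\mathsf E].
\]
By purity $\KQ^\xi(T)$ is $\pi_0$ of the sections of $G$ with support in $T$. It suffices to show that our class vanishes in this group.

The summand of $\mathsf E^\xi$ with support in a closed point $y$ is $\pi_{1+(1)}\mathsf E(k(y))$. Since $\pi_{1+(1)}\s_1\kq=0$, the element $\eta\etop$ lifts to $\f_2\kq$. So our class comes from $(\f_2\kq)^\xi(T)$. Slices are $\MZ$-modules and have Thom isomorphisms, whence
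\[
(\s_2\kq)^\xi(T)\cong H^{4,3}(T,\Z/2)\oplus\CH^3(T).
\]
The second summand is zero. The function fields of $T$ and of its \'etale neighborhoods have $2$-cohomological dimension at most three. By the Beilinson--Lichtenbaum theorem the first summand is therefore $H^4_{\text{\'et}}(T,\Z/2)$. This vanishes because $T$ is an affine surface over a finite field.

Hence our class comes from $(\f_3\kq)^\xi(T)$. Filter this group by codimension of support. The local terms are $\pi_{-1-(1)}\f_3\kq$ at generic points, $\pi_{0+(0)}\f_3\kq$ at curves, and $\pi_{1+(1)}\f_3\kq$ at closed points. We apply Lemma~\ref{lem:f3}. The first terms vanish by connectivity. The second vanish because $\I^3$ of a global function field is zero. The third map to zero in $\KQ^\xi(T)$.
\end{proof}

\begin{corollary}\label{cor:stable}
If $e(P)=0$, then $e(s)$ maps to zero in $\pi_0G_{\leq2}$.
\end{corollary}

\begin{proof}
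By \eqref{eq:niveau}, the hypothesis says that $e(s)$ is the sum of a boundary from $X_{(2)}$ and a class from $\pi_0G_{\leq0}$.
\end{proof}

\section{Punctured affine space over a discrete valuation ring}\label{sec:conn}

In this section and the next, $\OO$ is the localization of $R$ at a maximal ideal. It has uniformizer $\varpi$, fraction field $K$, and finite residue field $k$ of characteristic $p$. Let $i$ and $j$ be the inclusions of the closed and the generic point of $\Spec\OO$.

A \emph{special local ring} is the henselian local ring $A$ of a smooth $\OO$-scheme at a point of its special fiber. Those of dimension one are discrete valuation rings, which we denote by $\OO'$, with fields $K'$ and $k'$. Every finitely generated extension of $k$ occurs as some $k'$. We have
\[
(i_*\mathcal F)(A)=\mathcal F(A/\varpi),\qquad(j_*\mathcal F)(A)=\mathcal F(A[1/\varpi]).
\]
In particular $i_*$ commutes with homotopy sheaves. The next lemma is known, compare \cite{DKO,SS}; we include the short proof.

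\begin{lemma}\label{lem:acyclic}
Let $A$ be a special local ring and $M$ a strictly $\A^1$-invariant sheaf over $K$. Then $H^n(A[1/\varpi],M)=0$ for $n>0$. Consequently $j_*$ commutes with the homotopy sheaves of objects of $\SH^{S^1}(K)$ and of simply connected motivic spaces.
\end{lemma}

\begin{proof}
Represent a class on the generic fiber of a smooth $\OO$-scheme $U$. It vanishes generically, so it is supported on a nowhere dense closed subset of $U_K$. The closure $Z$ of this subset is nowhere dense in both fibers. We apply Gabber's presentation lemma over a discrete valuation ring \cite{SS,DHKY}. Nisnevich locally it gives a smooth $V$ and an \'etale map $U\to\A^1_V$ which identifies $Z$ with a closed subscheme finite over $V$ and is a Nisnevich neighborhood of it.

Let $\mathcal F\in\SH^{S^1}(\OO)$ be $j_*$ of the Eilenberg--MacLane spectrum of $M$. By excision our class comes from a class of $\mathcal F$ on $\PP^1_V$ with support in $Z$. This class vanishes on the section at infinity. By homotopy invariance it vanishes on $\A^1_V$, and hence on $U$. The last assertion follows from the Postnikov tower.
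\end{proof}

A \emph{unit symbol} over a ring $B$ is a product $[u_1]\cdots[u_n]$ with $u_i\in B^\times$.

\begin{lemma}\label{lem:symbols}
\begin{enumerate}
\item For $n\geq2$, the group $\KMW_n(K')$ is generated by unit symbols over $\OO'$ and by products $[u_1]\cdots[u_{n-1}][\varpi]$ with $u_i\in\OO'^\times$.
\item Let $B$ be a henselian local ring of a smooth $k$-scheme. Then $\KMW_n(B)$ is generated by unit symbols for $n\geq1$, and $\GW(B)$ and $\W(B)$ are generated by the forms $\langle u\rangle$ with $u\in B^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from graded commutativity and the relations $[ab]=[a]+[b]+\eta[a][b]$ and $[\varpi][\varpi]=[-1][\varpi]$.

By Kerz \cite[Proposition 10, Theorem 13]{Ke}, the unramified Milnor $K$-groups of $B$ are generated by unit symbols. They are the quotients $\KMW_m(B)/\eta\KMW_{m+1}(B)$. Hence the elements $\eta^m[u_1]\cdots[u_{n+m}]$ generate $\KMW_n(B)$ modulo $\eta^N\KMW_{n+N}(B)$, for every $N$. Over the fraction field $F$ of $B$ we have $\eta^N\KMW_{n+N}(F)=\I(F)^N\cdot\KMW_n(F)$ for $n\geq0$. This is zero for large $N$, as $F$ has finite transcendence degree over $\FF_p$. The first relation above removes the powers of $\eta$.
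\end{proof}

Let $Y=\Lmot(\A^r\smallsetminus0)$ over $\OO$. The fiber of $Y\to j_*j^*Y$ is trivial over $K$. By the localization theorem \cite{MV} it has the form $i_*\mathcal Y$ for a pointed motivic space $\mathcal Y$ over $k$.

\begin{proposition}\label{prop:conn}
The sheaf $Y$ is $(r-2)$-connected, and $\mathcal Y$ is $(r-3)$-connected.
\end{proposition}

\begin{proof}
We first show that $Y(\OO')$ is $(r-2)$-connected. By \cite{AHW} it is the simplicial set of unimodular rows of length $r$ over $\OO'[\Delta^\bullet]$. It suffices to extend every map from $\partial\Delta^m$ to $\Delta^m$ for $m\leq r-1$. Put $\delta=t_0\cdots t_m$. We are given a row $v$ over $\OO'[\Delta^m]$ which is unimodular modulo $\delta$, and we may alter it by multiples of $\delta$.

The ring $k'[\Delta^m]$ has stable rank at most $r$, so we can make $v$ unimodular modulo $\varpi$. The values of $-v/\delta$ on the generic fiber lie in a proper closed subset of $\A^r_{K'}$, since $m<r$. Choose $c\in(\varpi\OO')^r$ outside this subset. Then $v+\delta c$ has no zero on either fiber, as required.

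It follows that $\mathcal Y(k')$ is $(r-3)$-connected for all $k'$, and so $\mathcal Y$ is $(r-3)$-connected. By Lemma~\ref{lem:acyclic}, $Y$ is $(r-3)$-connected and there is an exact sequence
\[
\pi_{r-1}Y\to j_*\KMW_r\xrightarrow{\partial}i_*\pi_{r-2}\mathcal Y\to\pi_{r-2}Y\to0 .
\]
The section $\partial([t_1]\cdots[t_{r-1}][\varpi])$ over $\Gm^{r-1}$ defines a map $\KMW_{r-1}\to\pi_{r-2}\mathcal Y$. Over $\OO'$ the map $\partial$ is surjective and kills unit symbols. So $\KMW_{r-1}\to\pi_{r-2}\mathcal Y$ is surjective on fields by Lemma~\ref{lem:symbols}(1), and is therefore an epimorphism. Units lift from $A/\varpi$ to $A$, so Lemma~\ref{lem:symbols}(2) shows that $\partial$ is surjective on every special local ring. Thus $\pi_{r-2}Y=0$.
\end{proof}

\section{From the generic fiber to the special fiber}\label{sec:psi}

For a sheaf of spectra $\mathcal F$ on $\Sm_\OO$ let $i^{-1}\mathcal F$ be its pullback to $\Sm_k$, that is, the sheafified left Kan extension. Put $i^*\mathcal F=\Lmot i^{-1}\mathcal F\in\SH^{S^1}(k)$. We regard abelian sheaves as sheaves of spectra. Both $i^*$ and
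\[
\Psi=i^*j_*\colon\SH^{S^1}(K)\to\SH^{S^1}(k)
\]
are exact and preserve connectivity, the latter by Lemma~\ref{lem:acyclic}. The unit of the adjunction and multiplication by $[\varpi]$ define maps
\[
u\colon\bS_n\to\Psi\bS_n,\qquad v\colon\bS_{n-1}\to\Psi\bS_n .
\]

\begin{lemma}\label{lem:lowdim}
Let $\mathcal Q$ be an abelian sheaf on $\Sm_\OO$. If $\mathcal Q$ vanishes on special local rings of dimension one, then $\pi_0i^*\mathcal Q=0$. If it also vanishes on those of dimension two, then $\pi_1i^*\mathcal Q=0$. The same statements hold for $\Lmot$ of an abelian sheaf on $\Sm_k$, with henselian local rings of dimensions zero and one.
\end{lemma}

\begin{proof}
Let $M$ be strictly $\A^1$-invariant over $k$. Since $M$ is unramified, a map from any sheaf to $i_*M$ is determined by its values on the rings $\OO'$. The first claim follows, because $\Hom(\pi_0i^*\mathcal Q,M)=\Hom(\mathcal Q,i_*M)$.

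For the second we must split any extension $0\to i_*M\to\mathcal E\to\mathcal Q\to0$. A section of $\mathcal E$ over $U$ defines sections of $M$ at the generic points of $U_k$. They extend over all points of codimension one of $U_k$, and therefore over $U_k$. This gives a retraction $\mathcal E(U)\to M(U_k)$, compatible with smooth maps. It is compatible with the inclusion of a smooth relative divisor $D\subset U$, because $\mathcal E=i_*M$ at the generic points of $D_k$, viewed as points of $U$. Every morphism in $\Sm_\OO$ is locally a composite of these two kinds of maps. The proof over $k$ is the same.
\end{proof}

\begin{lemma}\label{lem:pi0}
For $n\geq2$ the map $(u,v)\colon\KMW_n\oplus\KMW_{n-1}\to\pi_0\Psi\bS_n$ is an epimorphism.
\end{lemma}

\begin{proof}
A map $\pi_0\Psi\bS_n\to M$ is a map $j_*\KMW_n\to i_*M$, and is determined by its values on the groups $\KMW_n(K')$. Apply Lemma~\ref{lem:symbols}(1).
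\end{proof}

We need two facts about the motivic complexes $\Z(m)$ on $\Sm_\OO$. There is a localization triangle $i_*\Z(m-1)[-2]\to\Z(m)\to j_*\Z(m)$ \cite{Ge}. Moreover $i^{-1}\Z(m)\simeq\Z(m)$, because over fields and Dedekind rings these complexes are locally left Kan extended from smooth $\Z$-algebras \cite[Section 7]{BEM}, \cite{Bo}. Thus $\Psi\Z(m)$ is an extension of $\Z(m-1)[-1]$ by $\Z(m)$, where $\Z(-1)=0$. It follows that
\begin{equation}\label{eq:weights}
\Omega^r_{\Gm}\Psi(\Z(r)[r])\simeq\Z,\qquad\Omega^r_{\Gm}\Psi\Z(m)\simeq0\quad\text{for }m<r.
\end{equation}

\begin{lemma}\label{lem:witt}
We have $\pi_1\Psi\GW=0$ and $(\pi_1\Psi\I^{r+1})_{-r}=0$.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the sheaf of connective spectra on $\Sm_\OO$ obtained by group completing the stack of nondegenerate symmetric bilinear bundles. Put $\mathcal G=\pi_0\mathbf G$. Define $\mathbf G_k$ and $\mathcal G_k$ on $\Sm_k$ in the same way.

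\emph{Step 1: $\pi_1i^*\mathcal G=0$.} The stack is smooth with affine diagonal, so $i^{-1}\mathbf G\simeq\mathbf G_k$ by \cite[Appendix A]{EHKSY}. Hence $\pi_0i^{-1}\mathcal G=\mathcal G_k$, and $(\pi_1i^{-1}\mathcal G)(k')$ is a quotient of the cokernel of $\pi_1\mathbf G(\OO')\to\pi_1\mathbf G_k(k')$. For odd $p$ this cokernel is zero, because orthogonal groups are smooth and $\OO'$ is henselian. For $p=2$ it is zero by Lemma~\ref{lem:fields}(3). By Lemma~\ref{lem:lowdim}, $\pi_1i^*\mathcal G$ injects into $\pi_1\Lmot\mathcal G_k$.

The map $\mathcal G_k\to\GW$ is an epimorphism by Lemma~\ref{lem:symbols}(2). Its kernel vanishes on fields and on discrete valuation rings \cite[Chapter IV, \S3]{MH}. So Lemma~\ref{lem:lowdim} gives $\pi_1\Lmot\mathcal G_k=0$.

\emph{Step 2: $\pi_1\Psi\GW=0$.} Purity for $\KQ$ and Lemma~\ref{lem:acyclic} give a residue map $\partial\colon j_*\GW\to i_*\W$. It is an epimorphism by Lemma~\ref{lem:symbols}(2). The map $\mathcal G\to\ker\partial$ is bijective on each $\OO'$.

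It is surjective on a special local ring $A$ of dimension two. Indeed, a form over the fraction field with trivial residues has a unimodular lattice at every prime of height one \cite[Chapter IV, \S3]{MH}. We may take almost all these lattices to be spanned by one fixed basis. Their intersection is then a reflexive, hence free, $A$-module on which the form is unimodular.

Apply Lemma~\ref{lem:lowdim} to the kernel and the cokernel of $\mathcal G\to\ker\partial$. Together with Step 1 this gives $\pi_1i^*\ker\partial=0$. Since $i^*i_*\W\simeq\W$, the claim follows.

\emph{Step 3.} Over $K$, the sheaf $\GW/\I^{r+1}$ is an iterated extension of $\Z$ and the sheaves $\KM_m/2$ for $1\leq m\leq r$. By the Milnor conjecture $\KM_m/2$ is the cofiber of $\tau\colon\Z/2(m-1)[m]\to\Z/2(m)[m]$. So \eqref{eq:weights} shows that $\Omega^r_{\Gm}\Psi(\GW/\I^{r+1})$ is $\Z/2$, placed in degree zero. Therefore $(\pi_1\Psi\I^{r+1})_{-r}$ injects into $(\pi_1\Psi\GW)_{-r}=0$.
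\end{proof}

Our input on the higher homotopy of spheres concerns characteristic zero only.

\begin{theorem}[\cite{ABH,RSO,Ro1}]\label{thm:oneline}
Over a field of characteristic zero, and for $r\geq4$, there is an exact sequence
\[
\KMW_r\oplus\KMW_{r+2}\xrightarrow{(\etop,\,\nu)}\pi_1\bS_r\to\pi_1(\Z(r)[r])\to0 .
\]
\end{theorem}

Here the simplicial suspension theorem and \cite[Theorem 1]{ABH} identify $\pi_1\bS_r\cong\pi_r(\A^r\smallsetminus0)$ with the stable sheaf $\pi_{1-(r)}\mathbf 1$. The latter is computed in \cite{RSO}. For the description by generators see \cite[Theorem 2.5]{Ro1} and the exact sequence following it. At the prime $2$ we need a more convenient generator than $\etop$.

\begin{lemma}\label{lem:kappa}
There is a map $\kappa\colon\Sigma\bS_1\to\bS_1$ in $\SH^{S^1}(\Z)$ which is zero over $\FF_2$, and such that Theorem~\ref{thm:oneline} holds with $\kappa$ in place of $\etop$.
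\end{lemma}

\begin{proof}
Let $w(t)=e_{12}(t)e_{21}(-t)e_{12}(t)\in\mathrm{SL}_2(\Z[t])$. The matrix $w(t)^2$ equals $1$ at $t=0$ and $-1$ at $t=1$. It is the identity modulo $2$. So it defines a loop $S^1\simeq\A^1/\{0,1\}\to\mathrm{PGL}_2$ which is constant over $\FF_2$. The group $\mathrm{PGL}_2$ acts on the fiber $\Sigma\bS_1$ of $\Sigma^\infty_{S^1}\PP^1_+\to\bS_0$, and the loop defines $\kappa$.

The complex realization of the loop generates $\pi_1\mathrm{SO}(3)$. So $\kappa$ realizes to its image under the $J$-homomorphism, which is the Hopf map. By the $r$-fold contraction of Theorem~\ref{thm:oneline}, over $\Q$ we have $\kappa=x\etop+y\nu$ with $x\in\GW(\Q)$ and $y\in\KMW_2(\Q)$. As $y$ realizes to zero, $x$ has odd rank. Then $x^2\equiv1$ modulo $2$, and so $\etop=x\kappa-xy\nu$.
\end{proof}

Define sheaves of spectra on $\Sm_\OO$ by
\[
\bY=\tau_{\leq1}\Sigma^{1-r}\Sigma^\infty Y,\qquad\bD=\operatorname{cofib}(\bY\to j_*j^*\bY).
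\]
We do not $\A^1$-localize $\bY$. By Proposition~\ref{prop:conn} and the ordinary Freudenthal theorem, $\pi_n\bY=\pi_{n+r-1}Y$ for $n\leq1$; this uses $r\leq2r-4$. We have $j^*\bY\simeq\tau_{\leq1}\bS_r$ and $\tau_{\leq1}i^*\bY\simeq\tau_{\leq1}\bS_r$. Put $\bM=\tau_{\leq1}i^*\bD$, and let $\iota$ be the composite
\[
\bS_{r-1}\xrightarrow{v}\Psi\bS_r\to\bM .
\]
The unit of $\KQ$ gives a map $\bY\to\tau_{\leq1}\Sigma^{(r)}\KQ$. By purity, the cofiber of $\KQ\to j_*\KQ$ is $i_*\Sigma^{(-1)}\KQ$. So we obtain a map $\epsilon\colon\bM\to\tau_{\leq1}\Sigma^{(r-1)}\KQ$.

\begin{theorem}\label{thm:dvr}
\begin{enumerate}
\item The spectrum $\bM$ is connective, and $\tau_{\leq1}\bD\simeq i_*\bM$.
\item The map $\iota$ is an epimorphism on $\pi_0$. The composite $\epsilon\iota$ is the unit map of $\KQ$, up to a unit of $\GW(k)$.
\item There are maps $b_1,b_2\colon\KMW_{r+1}\to\pi_1\bM$ such that, for every finite extension $k'/k$, the kernel of
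\[
\epsilon\colon(\pi_1\bM)_{-r}(k')\to\pi_{1+(1)}\KQ(k')
\]
is $b_1(\KMW_1(k'))+b_2(\KMW_1(k'))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Compare the long exact sequences of $Y\to j_*j^*Y$ and $\bY\to j_*j^*\bY$. By Lemma~\ref{lem:acyclic} and the five lemma, $\pi_n\bD\cong i_*\pi_{n+r-2}\mathcal Y$ for $n\leq1$. These sheaves vanish for $n<0$, and for $n=0,1$ they are direct images of strictly $\A^1$-invariant sheaves. Since $i^*i_*$ is the identity on $\SH^{S^1}(k)$, this proves (1). It also gives an exact sequence
\begin{equation}\label{eq:M}
\pi_1\bS_r\xrightarrow{u}\pi_1\Psi\bS_r\to\pi_1\bM\to\KMW_r\xrightarrow{u}\pi_0\Psi\bS_r\to\pi_0\bM\to0 .
\end{equation}
The first claim of (2) now follows from Lemma~\ref{lem:pi0}. The second holds because the boundary of $[\varpi]$ is, up to a unit, the fundamental class of $i$.

For the same reason $[\varpi]$ splits the cofiber sequence $\KQ\to i^*j_*\KQ\to\Sigma^{(-1)}\KQ$ in $\SH(k)$. Hence $\GW$ injects into $\pi_{0+(0)}i^*j_*\KQ$. This map factors through the $r$-fold contraction of $u\colon\KMW_r\to\pi_0\Psi\bS_r$, which is therefore injective. By \eqref{eq:M}, $(\pi_1\Psi\bS_r)_{-r}$ surjects onto $(\pi_1\bM)_{-r}$.

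Let $\mathbf J$ be the fiber of $\tau_{\leq1}\bS_r\to\tau_{\leq1}(\Z(r)[r])$ over $K$. By Theorem~\ref{thm:oneline} and Lemma~\ref{lem:kappa}, $\pi_0\mathbf J=\I^{r+1}$ and $\pi_1\mathbf J$ is the image of $(\kappa,\nu)$. There are exact sequences
\[
\pi_1\Psi\mathbf J\to\pi_1\Psi\bS_r\to\pi_1\Psi(\Z(r)[r]),\qquad
\pi_0\Psi(\pi_1\mathbf J)\to\pi_1\Psi\mathbf J\to\pi_1\Psi\I^{r+1}.
\]
The last term of each has trivial $r$-fold contraction, by \eqref{eq:weights} and Lemma~\ref{lem:witt}. The functor $\pi_0\Psi$ is right exact on strictly $\A^1$-invariant sheaves. Hence
\[
(\Psi\kappa,\Psi\nu)\colon\pi_0\Psi\bS_r\oplus\pi_0\Psi\bS_{r+2}\to\pi_1\Psi\bS_r
\]
becomes an epimorphism after $r$ contractions.

By Lemma~\ref{lem:pi0}, $(\pi_1\bM)_{-r}(k')$ is thus generated by the images of four maps.
\begin{itemize}
\item The map $\Psi\kappa\circ u$ equals $u\circ\kappa$, because $\kappa$ is defined over $\OO$. It is zero in $\pi_1\bM$.
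\item The map $\Psi\nu\circ u$ has source $\KMW_{r+2}$. It contributes nothing, since $\KMW_2(k')=0$.
\item The map $\Psi\nu\circ v$ defines $b_1\colon\KMW_{r+1}\to\pi_1\bM$.
\item The map $\Psi\kappa\circ v=v\circ\kappa$ defines $a\colon\KMW_{r-1}\to\pi_1\bM$. It is zero if $p=2$.
\end{itemize}
Put $b_2=a\circ\eta^2$ and $B=b_1(\KMW_1(k'))+b_2(\KMW_1(k'))$. The subgroup $\eta^2\KMW_1(k')$ of $\KMW_{-1}(k')\cong\W(k')$ is the fundamental ideal. So $B$ has index at most two in $(\pi_1\bM)_{-r}(k')$, and index one if $p=2$.

The composites $\epsilon b_1$ and $\epsilon b_2$ are elements of $\pi_{1+(2)}\KQ(k)=0$, so $B\subset\ker\epsilon$. By (2) and Lemma~\ref{lem:fields}(2), $\epsilon$ is surjective, and its target has order two if $p$ is odd. Hence $B=\ker\epsilon$.
\end{proof}

\section{The unstable obstruction groups}\label{sec:local}

Let $\mathcal S$ be the restriction to the small Nisnevich site of $X$ of the motivic localization of $P\smallsetminus0$ over $X$. On an open set where $P$ is trivial, $\mathcal S$ is the restriction of $\Lmot(\A^r\smallsetminus0)$. So $\mathcal S$ is $(r-2)$-connected by Proposition~\ref{prop:conn}. By affine representability \cite{AHW}, $\mathcal S(X)$ is the simplicial set of nowhere vanishing sections of $P$ over $X\times\Delta^\bullet$. In particular $P$ splits off a trivial line bundle if and only if $\mathcal S(X)$ is nonempty.

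Let $\mathbb S$ be the constant sheaf on the sphere spectrum, and put
\[
E=\tau_{\leq r+1}\operatorname{cofib}(\Sigma^\infty\mathcal S_+\to\mathbb S).
\]
The map from $\mathbb S$ defines a class in $\pi_0E(X)$. The section $s$ trivializes this class away from its zero scheme, and so lifts it to $\tilde e(s)\in\pi_0E_{\leq1}$.

\begin{lemma}\label{lem:freudenthal}
If $\tilde e(s)$ maps to zero in $\pi_0E(X)$, then $P$ has a nowhere vanishing section.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the fiber of $\Omega^\infty\Sigma^\infty\mathcal S_+\to\Omega^\infty\mathbb S$ over $1$. A nullhomotopy of $\mathbb S\to E$ is a global section of $\tau_{\leq r}\mathcal N$. By the Freudenthal theorem on stalks, $\mathcal S\to\mathcal N$ is an isomorphism on homotopy sheaves in degrees at most $2r-4$. As $r\geq4$, we obtain a global section of $\tau_{\leq r}\mathcal S$. It lifts to $\mathcal S$, since the further obstructions lie in Nisnevich cohomology of degree at least $r+2>\dim X$.
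\end{proof}

The unit of $\KQ$ gives a map $E\to\tau_{\leq r+1}G$. By the connectivity estimate following \eqref{eq:niveau}, truncating $G$ changes neither the groups $\pi_0G_{\leq n}$ nor the groups $\pi_nG_x$ with $n+\operatorname{codim}x\leq r+1$. Only these groups occur below, so we omit the truncation from the notation. The class $\tilde e(s)$ maps to $e(s)$.

\begin{proposition}\label{prop:compare}
\begin{enumerate}
\item For $x\in X_{(2)}\cup X_{(1)}$ the map $\pi_1E_x\to\pi_1G_x$ is surjective.
\item For $x\in X_{(1)}$ the map $\pi_0E_x\to\pi_0G_x$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ have codimension $c$, trivialize $P$ near $x$, and suppose $a=n+c-r\leq1$. If $x$ has characteristic zero, then $E\simeq\Sigma^r\tau_{\leq1}\bS_r$ over the local scheme of $x$, and
\[
\pi_nE_x\cong(\pi_a\bS_r)_{-c}(k(x)).
\]
If $x$ lies in a closed fiber $X_k$, the sheaf of sections of $E$ with support in $X_k$ is $\Sigma^{r-1}\bD$ near $x$. The point $x$ has codimension $c-1$ in $X_k$, so $\tau_{\geq2}\bD$ does not contribute to $\pi_nE_x$. Theorem~\ref{thm:dvr}(1) gives
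\begin{equation}\label{eq:Ex}
\pi_nE_x\cong(\pi_a\bM)_{-(c-1)}(k(x)),
\end{equation}
and the map to $\pi_nG_x$ is $\epsilon$.

For (1), Lemma~\ref{lem:fields} shows that the targets are generated by the elements $[u]$, respectively by $\etop$ and the elements $[u]\eta\etop$. All of these are defined on $\bS_r$ and on $\bS_{r-1}$. In a closed fiber we compose with $\iota$ and use Theorem~\ref{thm:dvr}(2).

For (2) in characteristic zero, the map is the isomorphism of Lemma~\ref{lem:fields}(1). In a closed fiber, $\iota$ gives a surjection $\GW(k(x))\to\pi_0E_x$ whose composite with $\epsilon$ is bijective.
\end{proof}

\begin{proposition}\label{prop:curve}
Let $x$ be a closed point. The kernel of $\pi_0E_x\to\pi_0G_x$ maps to zero in $\pi_0E_{\leq1}$.
\end{proposition}

\begin{proof}
Say $x\in X_k$, and trivialize $P$ on a Zariski neighborhood of $x$. We have $\KMW_1(k(x))=k(x)^\times$. By \eqref{eq:Ex} and Theorem~\ref{thm:dvr}(3), it suffices to treat a class $b([u])$, where $b\colon\KMW_{r+1}\to\pi_1\bM$ is a map of sheaves and $u\in k(x)^\times$.

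Choose an integral closed curve $C\subset X_k$ which passes through $x$ and is regular there. Let $\zeta$ be its generic point, $L$ its function field, and $\widetilde C$ its normalization. Since $\widetilde C$ is affine, $SK_1(\widetilde C)=0$ by \cite{BMS}. So there is $z\in K_2(L)$ with any prescribed tame symbol at $x$ and trivial tame symbol at all other closed points of $\widetilde C$. We have $K_2=\KMW_2$ for $L$ and its algebraic extensions, because $\I^3$ vanishes on them. Thus $z$ defines a class
\[
b(z)\in(\pi_1\bM)_{-(r-1)}(L)\cong\pi_1E_\zeta .
\]
Since $b$ commutes with residues, we can choose $z$ so that the boundary of $b(z)$ at $x$ is $b([u])$.

We claim that the boundary at any other closed point is zero. It can be computed after henselizing $X$ at that point. So it suffices to show that $z$ vanishes in $K_2$ of the fraction field of $B=\OO^h_{\widetilde C,y}$, for each $y\neq x$. As its tame symbol is trivial, it lies in the subgroup $K_2(B)$. This group is torsion of order prime to $p$, because $K_2$ of every global field of characteristic $p$ is so \cite{BT}. It is also uniquely $\ell$-divisible for all $\ell\neq p$. This follows from Gabber rigidity \cite{Ga}, since $B$ contains its residue field and $K_2$ of a finite field is zero. Hence $K_2(B)=0$.

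So $b([u])$ is the whole boundary of $b(z)$, and it dies in $\pi_0E_{\leq1}$.
\end{proof}

\section{The splitting theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw in Section~\ref{sec:euler} that the condition is necessary. Assume $e(P)=0$. By Lemma~\ref{lem:freudenthal} it suffices to show that $\tilde e(s)\in\pi_0E_{\leq1}$ dies in $\pi_0E_{\leq2}$. We compare the sequences \eqref{eq:niveau} for $E$ and for $G$.

By Corollary~\ref{cor:stable}, $e(s)$ is the boundary of an element of $\bigoplus_{X_{(2)}}\pi_1G_x$. Lift this element to $E$ by Proposition~\ref{prop:compare}(1), and subtract its boundary from $\tilde e(s)$. We get a class $e_1\in\pi_0E_{\leq1}$ which has the same image as $\tilde e(s)$ in $\pi_0E_{\leq2}$ and maps to zero in $\pi_0G_{\leq1}$.

By Proposition~\ref{prop:compare}(2), $e_1$ maps to zero in $\bigoplus_{X_{(1)}}\pi_0E_x$. So it is the image of some $e_0\in\bigoplus_{X_{(0)}}\pi_0E_x$. The image of $e_0$ in $\pi_0G_{\leq0}$ dies in $\pi_0G_{\leq1}$, and is therefore the boundary of an element of $\bigoplus_{X_{(1)}}\pi_1G_x$. Lift this element by Proposition~\ref{prop:compare}(1), and subtract its boundary from $e_0$. This does not change $e_1$.

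Now every component of $e_0$ lies in the kernel of $\pi_0E_x\to\pi_0G_x$. Proposition~\ref{prop:curve} gives $e_1=0$.
\end{proof}

\begin{remark}
The two generators in Theorem~\ref{thm:oneline} are removed for different arithmetic reasons. The contribution of $\nu$ dies on curves, by the vanishing of $SK_1$. The contribution of $\kappa$ is absent in characteristic two. In odd characteristic it dies on surfaces, by the affine Lefschetz theorem over a finite field. At no point do we need $\CH_0(X)$ to vanish.
\end{remark}

\end{document}
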